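# The Dotsenko–Dotsenko law for the specific heat of the random-bond Ising model on $\mathbb Z^2$ with weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model on $\mathbb Z^2$ with couplings $J_e=1+\lambda\omega_e$, where the $\omega_e$ are bounded i.i.d. variables of mean zero and variance one, for instance Bernoulli variables. We show that the quenched specific heat obeys
$$\lambda^2C_\lambda(\beta)=\log\Big(1+\frac{8\beta_0^2}{\pi}\lambda^2\log\frac1{|\beta-\beta_c(\lambda)|}\Big)+o(1)\qquad(\lambda\to0),$$
uniformly down to $|\beta-\beta_c(\lambda)|=e^{-\tau_0/\lambda^2}$. Here $\beta_0$ is Onsager's critical point and $\tau_0>0$ is a small constant. This is the double-logarithmic formula predicted by Dotsenko and Dotsenko. The proof adapts the renormalization and Khintchine-inequality method of Bourgain and of Liu, Shi and Zhang to the Kac–Ward operator, for which the disorder is marginal. The new ingredients are a scale-invariant norm in which the Khintchine inequality closes for the full Green's function, and a factorization of that function across scales.

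## 1. Introduction

Onsager [Ons44] showed that the specific heat of the square-lattice Ising model diverges at $\beta_0=\frac12\log(1+\sqrt2)$ like
$$A_0\log\frac1{|\beta-\beta_0|},\qquad A_0=\frac{8\beta_0^2}{\pi}.$$
What becomes of this singularity when the couplings are random is a basic question about disordered systems. The Harris criterion [Har74] does not answer it, since a logarithmic divergence is exactly the borderline case. Using replicas and a formal renormalization group, Dotsenko and Dotsenko [DD83] predicted that at distance $t$ from the critical point Onsager's logarithm is replaced by
$$g^{-1}\log\big(1+g\log(1/t)\big),\tag{1.1}$$
with $g$ proportional to the variance of the disorder. The theory was developed further in [Shk87, Lud90, Sha94]. Simulations support (1.1) [HPPV08], although they have also been read as evidence for a disorder-dependent critical exponent [KP94].

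Much less has been proved. There is a general lower bound on the correlation length exponent [CCFS86], and there is no latent heat [AW90]. Onsager's behavior survives weak *quasi-periodic* modulation of the couplings [GM24]. For independent disorder of strength $\lambda$, Mahfouf [Mah25] proved critical behavior on boxes of side $\lambda^{-3}$, up to logarithms; see also [AM25]. Formula (1.1), however, departs from Onsager's at leading order only on length scales $e^{c/\lambda^2}$. To our knowledge it has not been established on any such scale.

Our starting point is a different subject. Bourgain [Bou03] and Liu, Shi and Zhang [LSZ25] constructed extended states for Schrödinger operators on $\mathbb Z^d$, $d\ge5$, with decaying random potentials. They remove the non-random part of the Born series by a deterministic counterterm and bound the rest by a generalized Khintchine inequality. We carry this idea over to the Ising model, where the counterterm is the shift of the critical temperature. We prove (1.1), with its constants, in the limit where $\lambda\to0$ and $\lambda^2\log(1/t)$ stays below a fixed constant. This kind of limit is familiar from other marginal problems, such as directed polymers [CSZ17] and the four-dimensional Anderson Hamiltonian [GR26, DS26].

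### 1.1. Main results

We use the following notation.

- $\Lambda=(\mathbb Z/L\mathbb Z)^2$ with $L=2^n$, and $\Lambda^*=\frac{2\pi}L\Lambda$. Sites carry the sup-distance and momenta the Euclidean distance. We write $B_r=\{|x|\le r\}$, $\mathbb A_0=B_1$, and $\mathbb A_k=B_{2^k}\setminus B_{2^{k-1}}$ for $k\geq 1$.
- For a matrix, $|\cdot|$ is the Hilbert–Schmidt norm. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$.
- $\|\cdot\|_s$ is the $\ell^s$ norm of a function or of the entries of a kernel, and $\|X\|_{L^s}=(\mathbb E|X|^s)^{1/s}$.
- $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, with $C$ independent of $\lambda$, $L$ and $\beta$.

Let $\omega_e$ be bounded i.i.d. variables on the edges of $\mathbb Z^2$, with $\mathbb E\omega_e=0$ and $\mathbb E\omega_e^2=1$. Put $J_e=1+\lambda\omega_e$ and
$$\mathcal Z_\Lambda=\sum_{S\in\{\pm1\}^\Lambda}\exp\Big(\beta\sum_{e=\{x,y\}}J_eS_xS_y\Big),\qquad f(\beta)=\lim_{L\to\infty}L^{-2}\,\mathbb E\log\mathcal Z_\Lambda .$$
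The specific heat is $C_\lambda(\beta)=\beta^2f''(\beta)$. The critical point is $\beta_c(\lambda)=\inf\{\beta:\mathbb E\langle S_0\rangle^+_\beta>0\}$.

The Kac–Ward operator acts on functions of the oriented edges of $\Lambda$. Let $\bar e$ be the reversal of $e$, and $(Rv)(e)=v(\bar e)$. If $e'\ne\bar e$ starts where $e$ ends, let $T(e,e')=e^{i\angle(e,e')/2}$, where $\angle\in\{0,\pm\frac\pi2\}$ is the turning angle. The other entries of $T$ vanish. Set
$$H=R(w-T),\qquad w=\operatorname{diag}(w_e),\qquad w_e=\coth(\beta J_e).$$
This operator is self-adjoint (cf. [Lis14]). The *cell* $x$ consists of both orientations of the two edges from $x$ to its right and upper neighbors. Thus $H$ is a kernel of range one on $\Lambda$ with $4\times4$ entries, and only the blocks $H(x,x)$ are random.

Our first result bounds its Green's function.

**Theorem 1.1.** *There are $c_0,c,r_0,\lambda_0>0$, depending only on the law of $\omega_e$, with the following property. Let $0<\lambda\le\lambda_0$, $\mathcal I=[\beta_0-r_0,\beta_0+r_0]$, and*
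$$c_0/40\le\lambda^2n\le c_0.\tag{1.2}$$
*Then there is a deterministic $\beta_*=\beta_0+O(\lambda)$ such that for every $\beta\in\mathcal I$ with $t=|\beta-\beta_*|\ge L^{-1/3}$,*
$$\mathbb P\big(\operatorname{spec}H\cap[-ct,ct]\ne\emptyset\big)\le e^{-c/\lambda^2},\tag{1.3}$$
*and $G=(H-iL^{-20})^{-1}$ satisfies*
$$\Big(2^{-2k}\sum_{y\in\mathbb A_k}\mathbb E|G(0,y)|^{64}\Big)^{1/64}\lesssim2^{-k}\qquad(0\le k<n).\tag{1.4}$$

Our main result is the following.

**Theorem 1.2.** *There are $\tau_0,\lambda_0>0$, depending only on the law of $\omega_e$, with the following property. If $0<\lambda\le\lambda_0$ and*
$$e^{-\tau_0/\lambda^2}\le|\beta-\beta_c(\lambda)|\le r_0/2,$$
*then $f$ is twice differentiable at $\beta$, and*
$$\lambda^2C_\lambda(\beta)=\log\Big(1+A_0\lambda^2\log\frac1{|\beta-\beta_c(\lambda)|}\Big)+O(\lambda^{1/50}).\tag{1.5}$$

**Remark 1.1.**

- The theorem concerns the infinite system, on both sides of its true critical point.
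- Put $\tau=\lambda^2\log(1/|\beta-\beta_c|)$. Onsager's law would give a linear function of $\tau$, and a power law with a disorder-dependent exponent would give $a+be^{-c\tau}$. Both are excluded in this window.
- We do **not** obtain the asymptotics $\beta\to\beta_c$ at fixed $\lambda$, nor (1.5) for large $\tau$. Smallness of $\tau_0$ is used in contraction estimates, and to make strongly biased regions unlikely on the whole torus.

### 1.2. Ideas of the proof

In [Bou03, LSZ25] the Khintchine inequality replaces each free Green's function in a renormalized Born series by its square. That square is summable, and the decay of the potential allows the series to be stopped at a finite order.

Here the critical Green's function is of size $|x|^{-1}$. The sum of its squares is of order $\log L$, and the disorder does not decay. Every order in $\lambda^2\log L$ contributes to (1.5), so no finite expansion suffices. We proceed in three steps.

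- We apply a Khintchine-type inequality to $G$ itself. Concentration of the full resolvent also replaces diagrams in [BDH25]. The new point is a norm in which the square function of $G$ costs exactly $\sqrt{\log L}$, while an $\ell^2$ perturbation of the couplings costs no logarithm.
- We do not compute counterterms. An exact identity shows that the self-energy is Lipschitz with constant $O(\lambda^2\log L)$, and this locates $\beta_*$.
- We show that the Green's function and the correctors factorize across scales. The use of correctors and their sensitivity to resampling is borrowed from stochastic homogenization [GO11]. The factorization yields the flow $dZ/d\tau=-\frac12A_0Z^3$ for the renormalization factor $Z$ of the energy density. Then $\lambda^2C_\lambda$ is asymptotic to $A_0\int Z^2d\tau$.

### 1.3. Structure of the paper

Section 2 collects algebraic facts and kernel estimates. Section 3 proves the Khintchine inequality for $G$. Theorem 1.1 is proved in Section 4, the flow is derived in Section 5, and Theorem 1.2 is proved in Section 6. The proofs of the kernel estimates are in Appendix A.

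## 2. Preliminaries: symmetries and kernel estimates

### 2.1. The Kac–Ward operator

A translation-invariant kernel has symbol $\hat A(p)=\sum_yA(0,y)e^{ip\cdot y}$. For any kernel and $p\in\Lambda^*$, put $A_p(x,y)=A(x,y)e^{ip\cdot(y-x)}$. Since $H$ has range one, $H_p$ is also defined for all $p\in\mathbb R^2$.

For a constant $w>1$ one has the classical formula
$$\det(w-\hat T(p))=(1+w^2)^2-2w(w^2-1)(\cos p_1+\cos p_2).\tag{2.1}$$
It vanishes only for $p=0$ and $w=w_0:=\coth\beta_0=1+\sqrt2$. Note that $w_0^2-1=2w_0$.

Let $\theta(e)\in\{\pm1,\pm i\}$ be the direction of $e$. The vectors $\chi_j=\theta^j/2$, $j\in\mathbb Z/4\mathbb Z$, form an orthonormal basis of $\mathbb C^4$. They diagonalize the rotation by $\pi/2$, with distinct eigenvalues. Moreover,
$$R\chi_j=(-1)^j\chi_j,\qquad\hat T(0)\chi_j=\big(1+2\cos(\tfrac\pi4+\tfrac{j\pi}2)\big)\chi_j .$$
The last eigenvalue is $w_0$ for $j=0,-1$, and $1-\sqrt2$ otherwise. Let $\iota:\mathbb C^2\to\mathbb C^4$ have columns $\chi_0,\chi_{-1}$. We call its range *light* and the orthogonal complement *heavy*.

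Up to a commutator with $\hat T(0)$, whose light block vanishes, the linear part of $\hat T(p)$ is $\frac i2(P\hat T(0)+\hat T(0)P)$ with $P=\operatorname{diag}(p\cdot\theta)$. Since $\iota^*P\iota=\frac12(p_1\sigma_1+p_2\sigma_2)$, we get
$$-\iota^*R\big(\hat T(p)-\hat T(0)\big)\iota=\gamma(p)+O(|p|^2),\qquad\gamma(p)=\tfrac{w_0}2(p_1\sigma_2-p_2\sigma_1).\tag{2.2}$$

Let $R_e$ be the restriction of $R$ to the two orientations of $e$. The antiunitary map $(\mathcal Cv)(e)=\overline{\theta(e)v(e)}$ commutes with $T$ and anticommutes with each $R_e$. Hence it anticommutes with $H-i\eta$ for real $\eta$. It exchanges $\chi_0$ and $\chi_{-1}$. Direct calculation on the light space gives:

- **(S1)** A Hermitian $2\times2$ matrix that anticommutes with $\mathcal C$ is a real multiple of $\sigma_3$.
- **(S2)** If a $2\times 2$ matrix $X$ commutes with $\mathcal C$, then $X^*\sigma_3X=(\det X)\sigma_3$.

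### 2.2. A norm on kernels

Put $q=64$ and $\alpha=1-4/q$. Let $\varphi(m)=2^{-m/q}(1+m)^{-2}$ for $m\ge0$, and $\varphi(m)=1$ for $m<0$. Write $A^{[k]}(x,y)=A(x,y)\mathbf 1_{\mathbb A_k}(x-y)$, and define
$$\|A\|_*=\max\frac{2^{\alpha k}\,\|\mathbf 1_BA^{[k]}\mathbf 1_{B'}\|_q}{\varphi(k-i)\varphi(k-j)}.\tag{2.3}$$
The maximum runs over $0\le i,j\le k<n$ and all balls $B,B'$ of radii $2^i,2^j$. It is a maximum of at most $L^7$ weighted $\ell^q$ seminorms, and $\|A^*\|_*=\|A\|_*$.

For a kernel $A'$ and a function $v$, define the square functions
$$(A\diamond A')(x,y)=\Big(\sum_u|A(x,u)|^2|A'(u,y)|^2\Big)^{1/2},\qquad(A\diamond v)(x)=\Big(\sum_u|A(x,u)|^2|v(u)|^2\Big)^{1/2}.$$

**Lemma 2.1.** *The following hold with absolute constants.*

1. $\max|A(x,y)|\le\|A\|_*\lesssim\max(1+|x-y|)|A(x,y)|$, *and* $\|A\|_{\rm op}\lesssim L\|A\|_*$.
2. $\|A\diamond v\|_s\lesssim\sqrt n\,\|A\|_*\|v\|_s$ *for* $4\le s\le q$.
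3. $\|A\diamond A'\|_*\lesssim\sqrt n\,\|A\|_*\|A'\|_*$.
4. $\|AhA'\|_*\lesssim\|h\|_2\|A\|_*\|A'\|_*$ *for every block-diagonal* $h$.

**Lemma 2.2.** *Let $A$ be translation invariant. Suppose that for all neighbors $p,p'\in\Lambda^*$,*
$$|\hat A(p)|\le(|p|+L^{-1})^{-1},\qquad|\hat A(p)-\hat A(p')|\le L^{-1}(|p|+L^{-1})^{-2}.$$
*Then $\|A\|_*$ is bounded by an absolute constant.*

Both lemmas are proved in Appendix A.

We also use the Combes–Thomas bound [AW15, Chapter 10]. If $H$ has no spectrum in $[-a,a]$, where $0<a\le1$, then for real $\eta$,
$$|(H-i\eta)^{-1}(x,y)|\lesssim a^{-1}e^{-ca|x-y|}.$$

## 3. A Khintchine inequality for the Green's function

Let $X^{(u)}$ be obtained from $X$ by replacing the couplings of the cell $u$ with independent copies, and put $\nabla_uX=X^{(u)}-X$. The following inequality takes the place of Bonami's lemma in [LSZ25].

**Lemma 3.1** ([BBLM05, Theorem 2]). *For $s\ge2$,*
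$$\|X-\mathbb EX\|_{L^s}\lesssim\sqrt s\,\Big\|\Big(\sum_u|\nabla_uX|^2\Big)^{1/2}\Big\|_{L^s}.$$

It applies to matrices entry by entry. It also applies conditionally on any set of cells, with the sum restricted to the remaining cells.

**Lemma 3.2.** *Let $0\le X\le1$, and suppose that $\sum_u(X-X^{(u)})_+^2\le v$ outside an event of probability $\pi_1$. Then for $b>0$,*
$$\log\mathbb Ee^{b(X-\mathbb EX)}\le b^2(v+L^2e^b\pi_1).$$

*Proof.* The modified logarithmic Sobolev inequality [BLM13, Theorem 6.15] gives
$$\operatorname{Ent}(e^{bX})\le b^2\,\mathbb E\Big[e^{bX}\sum_u(X-X^{(u)})_+^2\Big]\le b^2(v+L^2e^b\pi_1)\,\mathbb Ee^{bX}.$$
So the derivative of $b^{-1}\log\mathbb Ee^{bX}$ is at most $v+L^2e^b\pi_1$. Integrate from $0$. ∎

**Conventions.** Put $\eta=L^{-20}$ and $\kappa=\lambda\sqrt n$. An absolute constant $K$ will be fixed in Section 4. Implicit constants may depend on $K$ and on the law of $\omega_e$. We then choose $c_0$ small, and finally $\lambda_0$. Thus $\kappa$ is as small as we wish, $\lambda\le\kappa^2$, and $L$ exceeds any fixed power of $1/\lambda$.

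An event is *exceptional* if its probability is $O(L^{-100000})$. All random variables whose norms we estimate are bounded by $L^{200}$, and we use moments of order at most $q$. Exceptional events therefore change these norms by $O(L^{-100})$. Errors $O(L^{-10})$ are called *negligible* and are omitted in Sections 3–5.

For $\zeta=(\beta,z)$ with $\beta\in\mathcal I$, $z=E\pm i\eta$ and $|E|\le1$, let $G=(H-z)^{-1}$ and $\bar G=\mathbb EG$. We call $\zeta$ **good** if
$$\mathfrak g(\zeta):=\mathbb E\min(\|G\|_*/K,1)\le\tfrac12 .$$
The function $\mathfrak g$ is continuous and takes the same value at $\bar\zeta=(\beta,\bar z)$.

The block $\delta_u=\nabla_uH$ is supported in the cell $u$ and has size $O(\lambda)$. If $\|G\|_*\le2K$, the resolvent identity gives
$$\nabla_uG=-G\tilde\delta_uG,\qquad\tilde\delta_u=\delta_u(1+G(u,u)\delta_u)^{-1}=\delta_u+O(\lambda^2).\tag{3.1}$$

**Lemma 3.3.** *There is $c_1>0$, independent of $c_0$, such that every good $\zeta$ satisfies*
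$$\mathbb P(\|G\|_*\ge K)\le e^{-c_1/\lambda^2},\qquad\mathbb P(\|G-\bar G\|_*\ge1)\le L^{-3}.$$

*Proof.* Suppose $\|G\|_*\le2K$, and let $\ell$ be a linear functional with $|\ell(A)|\le\|A\|_*$. Apply Lemma 2.1(4) to $h=\sum_ua_u\tilde\delta_u$ with $\|a\|_2=1$. By duality,
$$\sum_u|\ell(\nabla_uG)|^2\lesssim\lambda^2.\tag{3.2}$$

Let $X=\min(\|G\|_*/K,1)$. If $X>X^{(u)}$ for some $u$, then $\|G^{(u)}\|_*<K$. In that case (3.1), with the two configurations exchanged, and Lemma 2.1(4) give $\|G\|_*\le2K$. Taking for $\ell$ a norming functional of $G$, we conclude that $\sum_u(X-X^{(u)})_+^2\lesssim\lambda^2$ *everywhere*. Lemma 3.2 with $\pi_1=0$ yields the first bound. We take $c_0$ so small that $L^3e^{-c_1/(2\lambda^2)}\le L^{-100000}$.

Now let $\|\cdot\|_\circ$ be one of the seminorms in (2.3), and let $X=\min(\|G-\bar G\|_\circ,1)$. Lemma 3.1 with $s=q$, applied to each entry, and Lemma 2.1(3) give
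$$\mathbb EX\lesssim\lambda\,\big(\mathbb E\|G\diamond G\|_\circ^q\big)^{1/q}\lesssim\kappa.$$
In particular $\mathbb EX\le\frac12$. By (3.2), $\sum_u(X-X^{(u)})_+^2\lesssim\lambda^2$ off an exceptional event. Lemma 3.2 with $b=40\log L$ gives
$$\mathbb P(X=1)\le e^{-b/2+Cb^2\lambda^2}\le L^{-10}.$$
Sum over the seminorms. ∎

**Lemma 3.4.** *Let $\zeta$ be good and $4\le s\le q$. Let $v(x)$ and $b_u(x)$ be stationary, and suppose that off an exceptional event*
$$|\nabla_uv(x)|\le C\lambda|G(x,u)||v(u)|+b_u(x).$$
*Then*
$$\|v(0)-\mathbb Ev\|_{L^s}\lesssim\kappa|\mathbb Ev|+\Big\|\Big(\sum_ub_u(0)^2\Big)^{1/2}\Big\|_{L^s}.$$

*Proof.* Apply Lemma 3.1 to $v(x)$ and average the $s$-th powers over $x$. By Lemma 2.1(2), the first term contributes at most $C\kappa\|v(0)\|_{L^s}$. Absorb its fluctuating part on the left. ∎

## 4. Green's function estimates: Proof of Theorem 1.1

### 4.1. Correctors and the self-energy

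The symbol of $\bar G$ has a definite imaginary part, of size at least $c\eta$. Denote the inverse of this symbol by $\Gamma(p,\zeta)$. Define the *corrector* and the *self-energy* by
$$\Psi_{p,\zeta}(x)=\sum_yG_p(x,y)\,\Gamma(p,\zeta),\qquad\Sigma(p,\zeta)=\Gamma(p,\zeta)-R(\mathbb Ew_e-\hat T(p))+z.$$
The corrector is a stationary field of $4\times4$ matrices, and
$$\mathbb E\Psi_{p,\zeta}=I,\qquad(H_p-z)\Psi_{p,\zeta}=\Gamma(p,\zeta).\tag{4.1}$$
For matrix fields write $\langle X,Y\rangle=L^{-2}\sum_x\mathbb E[X(x)^*Y(x)]$.

**Lemma 4.1.** *Let $\zeta,\zeta'$ be good and $p,p'\in\Lambda^*$. Let $H'$ be the operator at $\beta'$. Then*
$$\|\Psi_{p,\zeta}(0)-I\|_{L^q}\lesssim\kappa,\qquad|\Sigma(p,\zeta)|\lesssim\lambda,\tag{4.2}$$
$$\Gamma(p,\zeta)-\Gamma(p',\zeta')=\big\langle\Psi_{p',\bar\zeta'},(H_p-H'_{p'}-z+z')\Psi_{p,\zeta}\big\rangle,\tag{4.3}$$
$$|\Sigma(p,\zeta)-\Sigma(p',\zeta')|\lesssim\kappa^2(|p-p'|+|\zeta-\zeta'|).\tag{4.4}$$

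*Proof.* By (3.1), $\nabla_u\Psi=-G_p\tilde\delta_u\Psi$, so Lemma 3.4 gives the first bound. Taking expectations in (4.1) gives $\Sigma=\mathbb E[(H-\mathbb EH)(0,0)\Psi(0)]$, which is $O(\lambda)$.

By (4.1),
$$\langle\Psi_{p',\bar\zeta'},(H_p-z)\Psi_{p,\zeta}\rangle=\Gamma(p,\zeta),\qquad\langle(H'_{p'}-\bar z')\Psi_{p',\bar\zeta'},\Psi_{p,\zeta}\rangle=\Gamma(p',\zeta').$$
Subtracting gives (4.3).

The random part of the operator in (4.3) has norm $O(\lambda|\beta-\beta'|)$. Its mean is translation invariant and has norm $O(|p-p'|+|\zeta-\zeta'|)$. Write each corrector as $I+(\Psi-I)$. For the mean operator, the terms linear in $\Psi-I$ vanish, and the quadratic term is bounded by (4.2). This proves (4.4). ∎

### 4.2. The continuity argument

Define the *effective mass*
$$\mu(\beta)=\operatorname{Re}\,\chi_0^*\,\Gamma(0,(\beta,i\eta))\,\chi_0 .$$
It is continuous on $\mathcal I$.

**Lemma 4.2.** *There are absolute constants $r_0,c_2,C_0>0$ with the following property. Suppose that $(\beta,i\eta)$ and $\zeta=(\beta,E+i\eta)$ are good, $|\mu(\beta)|\ge1/L$, and $|E|\le c_2|\mu(\beta)|$. Then*
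$$|\Gamma(p,\zeta)^{-1}|\le\frac{C_0}{|p|+|\mu(\beta)|},\qquad\|\bar G\|_*\le C_0.\tag{4.5}$$

*Proof.* Let $E=0$ first. The law of the couplings is rotation invariant, so $\Gamma(0)$ is diagonal in the basis $\chi_j$. It anticommutes with $\mathcal C$. By (4.4) with $\zeta'=\bar\zeta$, it is Hermitian up to $O(\eta)$. Hence its light block is $\mu\sigma_3+O(\eta)$. By (4.2), its heavy entries are $\pm2\sqrt2+O(r_0+\lambda)$.

Let $|p|\le p_0$, a small absolute constant. By (4.4), the off-diagonal blocks of $\Gamma(p)$ are $O(|p|)$. The Schur complement formula and (2.2) give
$$\Gamma(p)^{-1}=\iota\,s(p)^{-1}\iota^*+O(1),\qquad s(p)=\iota^*\Gamma(p)\iota+O(|p|^2),\tag{4.6}$$
where
$$s(p)=\mu\sigma_3+\gamma(p)+O(\kappa^2|p|+|p|^2+\eta).$$
Here we used $(\mu\sigma_3+\gamma(p))^2=\mu^2+w_0^2|p|^2/4$, which also gives the first bound in (4.5) for $|p|\le p_0$.

For $|p|\ge p_0$ we have $\Gamma(p)=R(w_0-\hat T(p))+O(r_0+\lambda)$. This has a bounded inverse by (2.1) if $r_0$ is small. Every constant that depends on $K$ is multiplied by $\kappa^2$ or $\lambda$, so the resulting bound is absolute.

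By (4.4), turning on $E$ changes $\Gamma$ by at most $3|E|$. So the bound persists for small $c_2$. Again by (4.4), $\Gamma$ is Lipschitz in $p$ with an absolute constant. Lemma 2.2 now bounds $\|\bar G\|_*$. ∎

*Proof of Theorem 1.1.* At the endpoints of $\mathcal I$, the operator $H$ has a deterministic gap by (2.1). By the Combes–Thomas bound and Lemma 2.1(1), $\|G\|_*\le C_1$ there for $z=i\eta$, with $C_1$ absolute. Fix
$$K=8(C_0+C_1+1).$$
Lemma 3.3 shows that under the hypotheses of Lemma 4.2,
$$\mathfrak g(\zeta)\le(C_0+1)/K+L^{-3}\le\tfrac14.\tag{4.7}$$

The two endpoints are good, and $\mu=\coth\beta-w_0+O(\lambda)$ at both. Let $\beta_-$ be the first point of $\mathcal I$ with $\mu=1/L$, and $\beta_+$ the last point with $\mu=-1/L$. By (4.7), the continuous function $\mathfrak g(\beta,i\eta)$ takes no value in $(\frac14,\frac12]$ outside $(\beta_-,\beta_+)$. So all these points are good. Repeating the argument in $E$, we find that $(\beta,E+i\eta)$ is good for $|E|\le c_2|\mu(\beta)|$.

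For any two good points $\beta<\beta'$, (4.4) gives $\mu(\beta)-\mu(\beta')\asymp\beta'-\beta$. In particular $\beta_+-\beta_-\lesssim1/L$. Put $\beta_*=\beta_-$. Then $|\mu(\beta)|\asymp t$ for $t\ge L^{-1/3}$, and $\beta_*=\beta_0+O(\lambda)$ by (4.2).

Bound (1.4) follows from Lemma 3.3 and stationarity. For (1.3), apply Lemma 3.3 to an $L^{-2}$-net of energies $|E|\le c_2|\mu|$. Off an event of probability $L^3e^{-c_1/\lambda^2}$, which is exceptional, we have $\|G\|_{\rm op}\lesssim L$ at every point of the net. Hence no eigenvalue lies within $L^{-2}$ of the net. ∎

## 5. The renormalization flow

From now on $z=i\eta$ and $t=|\beta-\beta_*|\ge L^{-1/3}$. Off an exceptional event $\|G\|_{\rm op}\lesssim L$, so replacing $z$ by $\bar z$ changes $G$, $\Gamma$ and the correctors negligibly. Put
$$\varepsilon=\lambda^{1/10},\qquad\tau=\lambda^2\log(1/t),\qquad\Psi=\Psi_{0,\zeta},\qquad\psi=\Psi\iota.$$

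### 5.1. The running quantities

The corrector $\Psi$ commutes with $\mathcal C$. By (S1), for an edge $e$ in the cell $x$ we can define a real variable $d_e$ by
$$\psi(x)^*R_e\psi(x)=\tfrac12d_e\,\sigma_3 .$$
By lattice symmetry its law does not depend on $e$. Let $\dot H_p(x,y)=ip\cdot(y-x)H(x,y)$, which is deterministic. Define
$$Z=\mathbb Ed_e,\qquad V(p)=\langle\psi,\dot H_p\psi\rangle,\qquad\mathsf c=-\sum_y\mathbb E\operatorname{tr}\big[G(0,y)R\,G(0,y)^*R\big].$$
If $\Psi=I$, then $d_e=1$ and $V=\gamma$. We measure errors by
$$U=\operatorname{Var}d_e,\qquad\nu=\max_{|p|=1}|V(p)-\gamma(p)|,\qquad r=(\varepsilon^{2/5}+U+\nu^2)^{1/2}.$$
By (4.2), $Z=1+O(\kappa)$ and $r\le1$.

In Sections 5.1–5.4, $\beta$ and $\beta'$ lie on the same side of $\beta_*$, and primes refer to $\beta'$. We assume that
$$\tau\ge\varepsilon,\qquad t'\ge L^{-1/3},\qquad N:=\log(t/t'),\qquad\varepsilon\le\lambda^2N\le2\varepsilon.$$

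**Theorem 5.1.** *Under these assumptions,*
$$r'\le(1+C\varepsilon)r,\qquad Z'=Z-\tfrac12A_0\lambda^2NZ^3+O(\varepsilon r),\qquad\mathsf c'=\mathsf c+\frac{4N}{\pi w_0^2}Z^2+O(Nr).$$

### 5.2. Separation of scales

For a stationary random kernel put
$$\mathcal N_s(A)^2=\sum_k2^k\Big(\sum_{y\in\mathbb A_k}\|A(0,y)\|_{L^s}^4\Big)^{1/2}.$$
This dominates $\sum_y\|A(0,y)\|_{L^s}^2$ up to a constant.

The norm $\sum_k2^k\|v\mathbf 1_{\mathbb A_k}\|_2$ is submultiplicative under convolution, up to a constant. Indeed, if $v,v'$ are supported in $\mathbb A_a,\mathbb A_b$ with $a\le b$, then $v*v'$ is supported in $B_{2^{b+1}}$, and $\|v*v'\|_2\lesssim2^a\|v\|_2\|v'\|_2$. The inequalities of Minkowski and Hölder now give
$$\mathcal N_s(A\diamond A')\lesssim\mathcal N_{s_1}(A)\,\mathcal N_{s_2}(A'),\qquad\tfrac1s=\tfrac1{s_1}+\tfrac1{s_2}\le\tfrac12.\tag{5.1}$$

Let $g(y)=\|G(0,y)\|_{L^q}$. By (1.4),
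$$\sum_{y\in\mathbb A_k}g(y)^s\lesssim2^{(2-s)k}\qquad(1\le s\le q).\tag{5.2}$$
So each shell contributes $O(1)$ to $\mathcal N_q(G)^2$. By the spectral gap and the Combes–Thomas bound, $G(x,y)$ is negligible for $|x-y|>\rho:=n^2/t$.

Let $D=G'-G=G(H-H')G'$. By Cauchy–Schwarz, $\|D(0,y)\|_{L^{32}}\lesssim tn$. The shell $\mathbb A_k$ therefore contributes $O(\min(1,2^ktn)^2)$ to $\mathcal N_{32}(D)^2$, and shells beyond $n^2/t'$ are negligible. Thus the shells with $2^k\le4\rho$ contribute $O(\log n)$, and all shells together contribute $O(N)$.

Let $M$ be the operator of averaging over balls of radius $\varrho=n^2\rho$, and put
$$Q=MG',\qquad\Phi=M\Psi'.$$
We have $Q=MD+MG$. The convolution inequality bounds $MD$, and $\|g\|_1\lesssim\rho$ bounds $MG$. Using also (5.2), we obtain
$$\mathcal N_{32}(D)+\mathcal N_{32}(Q)\lesssim\sqrt N,\qquad\|Q(0,y)\|_{L^q}\lesssim\varrho^{-1}\quad(|y|\le4\varrho).\tag{5.3}$$

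We record two further properties.

*Slow variation.* If $|u-x|\le\rho$, the averaging balls around $u$ and $x$ differ only within an annulus around $x$ of relative volume $O(n^{-2})$. Hence
$$\|\Phi(u)-\Phi(x)\|_{L^q}\lesssim n^{-2},\qquad|Q(u,y)-Q(x,y)|\le Q^\partial(x,y),\qquad\mathcal N_q(Q^\partial)\lesssim n^{-1/2}.\tag{5.4}$$
Here $Q^\partial(x,y)$ is $|B_\varrho|^{-1}$ times the sum of $|G'(\cdot,y)|$ over that annulus.

*Approximate independence.* By (3.1),
$$\nabla_u\Psi=-G\tilde\delta_u\Psi,\qquad\nabla_u\Phi=-Q\tilde\delta'_u\Psi',\qquad\nabla_uQ=-Q\tilde\delta'_uG'.\tag{5.5}$$
Since $t\le\lambda$, both $\tilde\delta_u$ and $\tilde\delta'_u$ equal $\delta_u+O(\lambda^2)$.

Let $\mathbb E_{\rm in}$ and $\mathbb E_{\rm out}$ denote conditioning on the cells inside and outside $B_{2\rho}$. By the conditional form of Lemma 3.1, $\Psi(x)-\mathbb E_{\rm in}\Psi(x)$ is negligible for $|x|\le1$. The same lemma, with (5.1) and (5.3), gives
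$$\|\Phi(0)-\mathbb E_{\rm out}\Phi(0)\|_{L^{32}}+\mathcal N_{32}(Q-\mathbb E_{\rm out}Q)\lesssim n^{-2},\tag{5.6}$$
where the last norm is computed on the row $x=0$.

### 5.3. Factorization

**Lemma 5.2.** *Let $W(x,y)=D(x,y)-\Psi(x)Q(x,y)$. Then*
$$\lambda\mathcal N_4(W)\lesssim\varepsilon^2,\qquad\|\Psi'(0)-\Psi(0)\Phi(0)\|_{L^4}\lesssim\varepsilon^{3/2}.$$

*Proof.* Put $X_s=\lambda\mathcal N_s(W)$. By (5.3), $X_{16}\lesssim\sqrt\varepsilon$. The shells with $2^k\le4\rho$ contribute $O(\lambda\sqrt{\log n})$ to $X_4$.

*The mean.* By (5.6) and $\mathbb E\Psi=I$, the kernel $\mathbb EW$ equals
$$W_0=(1-M)(\bar G'-\bar G)-M\bar G$$
up to $O(n^{-2})$ in $\mathcal N_4$. By (4.4) and (4.5), the symbol of $\bar G'-\bar G$ is $O\big(t/(|p|(|p|+t))\big)$. Also $|1-\hat M(p)|\lesssim\min(1,\varrho|p|)$. Plancherel's theorem gives $\|W_0(0,\cdot)\|_2^2\lesssim\log n$.

By (5.2) and (5.3), the $\ell^6$ norm of $W_0(0,\cdot)$ on $\mathbb A_k$ is $O(2^{-2k/3})$. Using $\|v\|_4^4\le\|v\|_2\|v\|_6^3$ on each shell, we get
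$$\mathcal N_4(W_0)^2\lesssim n^{3/4}(\log n)^{1/4}.$$
Hence $\lambda\mathcal N_4(\mathbb EW)\lesssim\lambda n^{2/5}\le\varepsilon^2$.

*The fluctuation.* From (3.1) and (5.5),
$$-\nabla_uW(x,y)=(G\delta_uW+W\delta_uG+W\delta_uD)(x,y)+G(x,u)\delta_u\Psi(u)\big(Q(u,y)-Q(x,y)\big)+\mathrm{err}_u(x,y).$$
Off an exceptional event, $\lambda^{-2}|\mathrm{err}_u(x,y)|$ is at most a constant times
$$|G(x,u)|\big(|G(u,y)|+|\Psi(u)||Q(x,y)|\big)+\big(|G'(x,u)|+(|\Psi(x)|+|\Psi(u)|)|Q(x,u)|\big)|G'(u,y)|.$$
We apply Lemma 3.1 to each entry and estimate the square functions.

- The last two terms contribute $O(\lambda)$ to $X_4$, by (5.1), (5.4) and $\lambda^2n\le1$.
-The term $W\delta_uD$ contributes $O(\sqrt\varepsilon\,X_{16/3})$, by (5.1) and (5.3).
- For $G\delta_uW$, let $x-y\in\mathbb A_k$ with $2^k>4\rho$. Only those $u$ with $u-y\in\mathbb A_{k-1}\cup\mathbb A_k\cup\mathbb A_{k+1}$ matter. Fix $y$, apply Lemma 2.1(2) with $s=4$, and take expectations. By stationarity, the contribution to $X_4$ is $O(\kappa X_4)$. The term $W\delta_uG$ is symmetric.

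Hölder's inequality gives $X_{16/3}\le X_4^{2/3}X_{16}^{1/3}$. Altogether,
$$X_4\le C\kappa X_4+C\varepsilon^{2/3}X_4^{2/3}+C\varepsilon^2.$$
Therefore $X_4\lesssim\varepsilon^2$ and $X_{16/3}\lesssim\varepsilon^{3/2}$.

Finally let $v=\Psi'-\Psi\Phi$. By (5.6), $\mathbb Ev=O(n^{-2})$. Up to terms whose square function is $O(\lambda^2\sqrt n)$ in $L^4$,
$$-\nabla_uv(x)=G(x,u)\delta_uv(u)+W(x,u)\delta_u\Psi'(u)+G(x,u)\delta_u\Psi(u)\big(\Phi(u)-\Phi(x)\big).$$
Lemma 3.4 and (5.4) give $\|v(0)\|_{L^4}\lesssim X_{16/3}+\lambda\lesssim\varepsilon^{3/2}$. ∎

Let $\Delta$ be the $2\times2$ kernel with symbol $\gamma(p)^{-1}\mathbf 1_{\{t'\le|p|\le t\}}$. Its entries are linear combinations of $\sigma_1$ and $\sigma_2$. By Plancherel's theorem,
$$\sum_u\Delta(0,u)^*\Delta(0,u)=\Big(\frac{2N}{\pi w_0^2}+O(1)\Big)I,\qquad\sum_u\Delta(0,u)^*\sigma_j\Delta(0,u)=0\quad(j=1,2).\tag{5.7}$$
The second identity holds because $\gamma(p)\sigma_j\gamma(p)$ changes sign when $p$ is rotated by $\pi/2$.

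**Lemma 5.3.** *We have*
$$\sum_u\|Q(0,u)-\iota\Delta(0,u)\psi(u)^*\|_{L^4}^2\lesssim r^2N,\qquad\|(1-\iota\iota^*)(\Phi(0)-I)\|_{L^6}\lesssim\varepsilon^2.$$

*Proof.* Let $\Psi'_p$ be the corrector at $(p,\zeta')$. For $|p|\le t$, (5.2) and (5.3) give
$$\mathcal N_{32}(G'_p-G)\lesssim\sqrt N+\sqrt{\log n}.$$
The field $\Psi'_p-\Psi$ has mean zero, and Lemma 3.4 yields
$$\|\Psi'_p(0)-\Psi(0)\|_{L^{16}}\lesssim\sqrt\varepsilon\qquad(|p|\le t).\tag{5.8}$$

By the definition of the correctors, up to negligible errors,
$$Q(0,u)^*=L^{-2}\sum_pe^{ip\cdot u}\,\Psi'_p(u)\,\Gamma'(p)^{-1}\hat M(p).\tag{5.9}$$
Replacing $\Psi'_p(u)$ by $\Psi(u)$ turns the right side into $\Psi(u)\,\mathbb EQ(0,u)^*$. In the mean square of the difference, stationarity lets us evaluate all correctors at $0$. Now sum over $u$, using Plancherel's theorem, (4.5), (5.8) and $|\hat M(p)|\lesssim(\varrho|p|)^{-1}$. This gives
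$$\sum_u\|Q(0,u)-\mathbb EQ(0,u)\Psi(u)^*\|_{L^2}^2\lesssim\varepsilon N.$$
With $L^{16}$ in place of $L^2$ the sum is $O(N)$. By Hölder's inequality, with $L^4$ it is $O(\varepsilon^{3/7}N)$.

Next, (4.3) and (5.8) show that for $|p|\le t$,
$$\iota^*\Gamma'(p)\iota=V(p)+O(t'+\sqrt\varepsilon|p|).$$
Insert this in (4.6). The momenta outside $[t',t]$ and the factor $\hat M$ together cost $O(\log n)$ in the squared $\ell^2$ norm. Hence
$$\sum_u|\mathbb EQ(0,u)-\iota\Delta(0,u)\iota^*|^2\lesssim(\varepsilon+\nu^2)N+\log n.$$
The first assertion follows.

By (4.6), $\Gamma'(p)^{-1}(1-\iota\iota^*)=O(1)$. So (5.9) gives
$$\sum_u\|(1-\iota\iota^*)Q(0,u)\|_{L^2}^2\lesssim1.$$
Interpolating with (5.3), the same sum with $L^8$ is $O(N^{4/5})$. Lemma 3.1 and (5.5) bound the second quantity by $C\lambda N^{2/5}\lesssim\varepsilon^2$. ∎

### 5.4. Proof of Theorem 5.1

Let $\Xi=\iota^*(\Phi(0)-I)\iota$. It has mean zero and commutes with $\mathcal C$. By (5.3), (5.5) and Lemma 3.1, $\|\Xi\|_{L^{16}}\lesssim\sqrt\varepsilon$. Lemmas 5.2 and 5.3 and (5.4) give
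$$\|\psi'(x)-\psi(x)(I+\Xi)\|_{L^4}\lesssim\varepsilon^{3/2}\qquad(|x|\le1).$$
By (S2), for $e$ in the cell $0$ we have, in $L^2$,
$$d'_e=d_e\det(I+\Xi)+O(\varepsilon^{3/2}).$$
By (5.6), we may treat $\Xi$ as independent of $(\psi(x))_{|x|\le1}$ at the cost of $O(n^{-2})$. Since $\det(I+\Xi)=1+\operatorname{tr}\Xi+\det\Xi$, we obtain
$$\begin{aligned}Z'\sigma_3&=Z\big(\sigma_3+\mathbb E[\Xi^*\sigma_3\Xi]\big)+O(\varepsilon^{3/2}),\\V'(p)&=V(p)+\mathbb E[\Xi^*V(p)\Xi]+O(\varepsilon^{3/2}|p|),\\U'&\le(1+C\varepsilon)U+C\|\operatorname{tr}\Xi\|_{L^2}^2+C\varepsilon^{3/2}.\end{aligned}\tag{5.10}$$

We compare $\Xi$ with the linear statistic
$$\Xi_0=-\frac Z2\sum_u\Delta(0,u)\,\sigma_3\sum_{e\in u}(w_e-\mathbb Ew_e),$$
where $e$ runs over the two edges of the cell $u$. In the formula $\nabla_u\Xi=-\iota^*Q(0,u)\tilde\delta'_u\psi'(u)$, make the following replacements:

1. $\iota^*Q(0,u)$ by $\Delta(0,u)\psi(u)^*$, using Lemma 5.3;
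2. $\tilde\delta'_u\psi'(u)$ by $\delta_u\psi(u)$, using (5.8);
3. $d_e$ by $Z$ in $\psi(u)^*\delta_u\psi(u)=\frac12\sum_{e\in u}(\nabla_uw_e)\,d_e\,\sigma_3$.

The result is $\nabla_u\Xi_0$. The errors have total mean square $O(\lambda^2Nr^2)$. By Lemma 3.1,
$$\|\Xi-\Xi_0\|_{L^2}\lesssim\sqrt\varepsilon\,r .$$

Since $\beta=\beta_0+O(\lambda)$, we have $\operatorname{Var}w_e=4w_0^2\beta_0^2\lambda^2(1+O(\lambda))$. Thus (5.7) gives
$$\operatorname{tr}\Xi_0=0,\qquad\mathbb E[\Xi_0^*\gamma(p)\Xi_0]=0,\qquad\mathbb E[\Xi_0^*\sigma_3\Xi_0]=-\tfrac12A_0\lambda^2NZ^2\sigma_3+O(\lambda).$$
Substituting in (5.10) yields the formula for $Z'$, together with
$$\nu'\le\nu+C\varepsilon r,\qquad U'\le U+C\varepsilon r^2.$$
These imply the bound on $r'$.

For $\mathsf c'$, write $G'=G+D$. The cross terms are supported in $|y|\le\rho$, where the shell bounds of Section 5.2 show that they total $O(\log n)$. By Lemmas 5.2 and 5.3,
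$$\sum_y\|D(0,y)-\psi(0)\Delta(0,y)\psi(y)^*\|_{L^2}^2\lesssim r^2N.$$
Also $\psi^*R\psi=Z\sigma_3+O(r)$ in $L^2$. Hence
$$\mathsf c'-\mathsf c=-Z^2\sum_y\operatorname{tr}\big[\sigma_3\Delta(0,y)\sigma_3\Delta(0,y)^*\big]+O(Nr),$$
and (5.7) finishes the proof. ∎

### 5.5. Integration of the flow

Define
$$F(\beta)=\frac1{2L^2}\,\mathbb E\log|\det(H-i\eta)|.$$

**Corollary 5.4.** *For $\beta\in\mathcal I$ with $t\ge L^{-1/3}$,*
$$Z=(1+A_0\tau)^{-1/2}+O(\lambda^{1/50}),\qquad\lambda^2\beta^2\,\partial_\beta^2F=\log(1+A_0\tau)+O(\lambda^{1/50}).$$

*Proof.* Differentiation gives
$$\partial_\beta^2F=\tfrac12\operatorname{Re}\,\mathbb E\operatorname{tr}\big(G\,\partial_\beta^2H-G\,\partial_\beta H\,G\,\partial_\beta H\big)(0,0).\tag{5.11}$$

Suppose first that $\tau\le2\varepsilon$. Then $\mathcal N_q(G)^2\lesssim\log\rho\lesssim\varepsilon\lambda^{-2}$. So $\lambda^2\mathsf c$ and $\lambda^2\partial_\beta^2F$ are $O(\varepsilon)$. Lemma 3.1 gives $\|\Psi(0)-I\|_{L^{32}}\lesssim\sqrt\varepsilon$. Both assertions follow, and moreover $r\lesssim\varepsilon^{1/5}$.

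If $\tau>2\varepsilon$, divide $[\varepsilon,\tau]$ into at most $1/\varepsilon$ intervals with lengths in $[\varepsilon,2\varepsilon]$. Apply Theorem 5.1 on each. Then $r\lesssim\varepsilon^{1/5}=\lambda^{1/50}$ throughout. Each step increases $Z^{-2}$ by $A_0\lambda^2N+O(\varepsilon r)$, which proves the formula for $Z$. Summing the increments of $\mathsf c$ gives
$$\lambda^2\mathsf c=\frac4{\pi w_0^2}\int_0^\tau\frac{ds}{1+A_0s}+O(\lambda^{1/50}).$$
In this range $\beta=\beta_0+O(\lambda)$ and $\partial_\beta H=-2w_0R+O(\lambda)$. So (5.11) equals $2w_0^2\mathsf c+O(\lambda^{-1})$, and the second assertion follows. ∎

## 6. The specific heat: Proof of Theorem 1.2

It remains to relate $F$ to $f$, and $\beta_*$ to $\beta_c$.

### 6.1. The free energy

For $h\in(\mathbb Z/2\mathbb Z)^2$, let $Y_h$ be the sum of $\prod_{e\in\xi}\tanh(\beta J_e)$ over even subgraphs $\xi$ of $\Lambda$ in the homology class $h$. The high-temperature expansion reads
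$$\mathcal Z_\Lambda=2^{L^2}\prod_e\cosh(\beta J_e)\sum_hY_h.$$
The Kac–Ward formula on the torus [Cim10] states that, for $\vartheta\in\{0,1\}^2$,
$$|\det H_{\pi\vartheta/L}|\prod_ew_e^{-2}=P_\vartheta^2,\qquad P_\vartheta=\sum_h(-1)^{h_1h_2+h_1+h_2+\vartheta\cdot h}\,Y_h.\tag{6.1}$$
The products run over unoriented edges.

**Lemma 6.1.** *Let $\beta\in\mathcal I$ and $t\ge L^{-1/3}$. Off an exceptional event,*
$$|P_\vartheta|=(1+O(L^{-1000}))|P_0|\qquad\text{for all }\vartheta.\tag{6.2}$$
*Consequently,*
$$f(\beta)=\log2+2\,\mathbb E\log\sinh(\beta J_e)+F(\beta)+O(1/L).\tag{6.3}$$

*Proof.* The four operators in (6.1) differ from $H$ by $O(1/L)$. Off an exceptional event they therefore have a common gap $[-ct,ct]$. Choose a constant $C$ larger than their norms, and expand
$$\log|x|=\log C-\sum_{j\ge1}\frac{(1-x^2/C^2)^j}{2j}.$$
The traces of the terms with $2j<L$ do not depend on $\vartheta$, because a closed walk of fewer than $L$ steps cannot wind around the torus. The other terms total $O(L^3e^{-ct^2L})$. This proves (6.2).

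Since $\sum_\vartheta P_\vartheta^2=4\sum_hY_h^2$, we get $\sum_hY_h\asymp|P_0|$. The gap allows us to replace $H$ by $H-i\eta$. Finally, cutting bonds along the boundaries of boxes shows that $f=L^{-2}\mathbb E\log\mathcal Z_\Lambda+O(1/L)$. ∎

### 6.2. The critical point

Let $\phi$ denote the random-cluster measure with cluster weight $2$ and edge probabilities $1-e^{-2\beta J_e}$. Superscripts $0$ and $1$ indicate free and wired boundary conditions. We use its standard properties [Gri06]: positive association, monotonicity in the couplings and boundary conditions, the domain Markov property, planar duality and the Edwards–Sokal coupling.

**Lemma 6.2.** *We have $|\beta_c-\beta_*|\le L^{-1/3}$. On each of the two intervals forming $\{\beta\in\mathcal I:t\ge L^{-1/3}\}$, the derivative $f''$ exists and is Lipschitz with constant $O(L^8)$.*

*Proof.* **Step 1: a dichotomy on the torus.** Let $\mathrm{rk}\in\{0,1,2\}$ be the dimension of the mod $2$ homology spanned by the open cycles. A uniformly chosen even subgraph of a random-cluster configuration has the high-temperature law [GJ09]. Therefore
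$$\pi_0:=\frac{Y_0}{\sum_hY_h}=\phi_\Lambda[2^{-\mathrm{rk}}]\in[\tfrac14,1].$$
The Fourier transform of a $\pm1$-valued function on $(\mathbb Z/2\mathbb Z)^2$ is either supported at one point or of constant modulus. By (6.1) and (6.2), off an exceptional event $\pi_0$ is thus within $O(L^{-1000})$ of $1$ or of $\frac14$.

Resampling one cell changes $\pi_0$ by $O(\lambda)$. So the indicator of $\{\pi_0>\frac12\}$ can change only if one of the two configurations is exceptional. By Lemma 3.1, its variance is $O(L^{-1000})$. Hence $\mathbb E\pi_0$ is within $O(L^{-1000})$ of $1$ or of $\frac14$. By continuity in $\beta$, the same alternative holds throughout each interval.

In the first case, the averaged probability of an open cycle with nonzero mod $2$ homology is $O(L^{-1000})$. In the second case the same is true of dual-open cycles, since $\mathrm{rk}=2$ excludes them.

**Step 2: exponential decay.** We treat the first case. The second is identical for the dual model, whose couplings are also i.i.d.

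The measure $\mathbb E\phi_\Lambda$ is invariant under lattice symmetries. It is positively associated, by monotonicity in $J$ and the Harris inequality. Let $B=B_{L/8}$ and $x\in\partial B$. Eight reflected and translated copies of the event $\{0\leftrightarrow x\text{ in }B\}$ together create a cycle that winds once around the torus. Hence
$$\mathbb E\langle S_0S_x\rangle_B^{\rm free}\le\mathbb E\phi_\Lambda(0\leftrightarrow x\text{ in }B)\le L^{-100}.$$

We now work on $\mathbb Z^2$. If $u+B$ lies in the interior of a box with plus boundary conditions, the Simon–Lieb inequality [Lie80] states that
$$\langle S_u\rangle^+\le\sum_{x\in u+\partial B}\langle S_uS_x\rangle^{\rm free}_{u+B}\,\langle S_x\rangle^+.$$
Except with probability $O(L^{-95})$, the coefficients sum to at most $\frac12$ for every $u\in B_{2L^2}$. Iterating $L$ times gives
$$\mathbb E\phi^1_{B_{2L^2}}(B_{L^2}\leftrightarrow\partial B_{2L^2})\le L^{-90}.$$

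For disjoint translates of $B_{2L^2}$, the averaged probability that all these crossings occur is at most the product of the bounds. This follows from the domain Markov property, monotonicity and independence of the couplings.

A long open path produces a self-avoiding chain of $j$ neighboring translates, centered in $L^2\mathbb Z^2$, whose annuli are crossed. There are at most $8^j$ such chains from a given start, and a fixed fraction of the boxes in each chain are disjoint. Therefore
$$\mathbb E\phi^1_{B_m}(0\leftrightarrow\partial B_m)\lesssim e^{-cm/L^2}\qquad(m\ge1).\tag{6.4}$$

**Step 3: conclusions.** In the first case (6.4) gives $\beta\le\beta_c$. In the second case only finitely many dual circuits surround the origin, so there is percolation and $\beta\ge\beta_c$. Comparison with the pure model gives $\beta_c=\beta_0+O(\lambda)$. Thus the left interval is of the first kind and the right interval of the second. This proves $|\beta_c-\beta_*|\le L^{-1/3}$.

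Up to a sum of smooth one-edge terms, the third $\beta$-derivative of a log-partition function is a sum of cumulants of at most three random-cluster edge variables, with bounded coefficients. In a set of two or three edges with diameter $m$, some edge $e$ is at distance at least $m/2$ from the others.

Let $B'$ be a box of radius comparable to $m$ around $e$ that avoids the other edges. The cumulant is then $O(\phi^1_{B'}(e)-\phi^0_{B'}(e))$. This difference is at most the wired probability that an endpoint of $e$ is connected to $\partial B'$. It is also at most the corresponding dual probability.

By (6.4), the third derivative of the averaged free energy per site is $O(L^8)$, uniformly in the volume. The limit $f$ therefore has the stated regularity. ∎

### 6.3. End of the proof

*Proof of Theorem 1.2.* Let $n_1=\lfloor c_0\lambda^{-2}\rfloor$, $n_2=\lfloor n_1/20\rfloor$ and $L_j=2^{n_j}$. Both sizes satisfy (1.2). Put $\tau_0=c_0/200$. The hypothesis of the theorem then implies $|\beta-\beta_c|\ge L_2^{-1/4}$.

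Let $a=L_2^{-9}$. Lemma 6.2, applied with $L_2$, gives
$$f''(\beta)=\frac{f(\beta+a)-2f(\beta)+f(\beta-a)}{a^2}+O(1).$$
Now apply (6.3) with $L_1$. Since $a^2L_1\ge1$, the quotient equals a weighted average of $\partial_\beta^2F$ over $[\beta-a,\beta+a]$, up to $O(1)$.

By Lemma 6.2 with $L_1$, the distance from any point of this interval to $\beta_*$ is comparable to $|\beta-\beta_c|$. Corollary 5.4 now gives (1.5). ∎

## Appendix A. Proofs of the kernel estimates

*Proof of Lemma 2.1.* The weight $\varphi$ satisfies $\varphi(m+1)\asymp\varphi(m)$ and, for $m\ge0$,
$$\sum_{a=0}^m\varphi(a)\varphi(m-a)\lesssim\varphi(m),\qquad\sum_{a\ge m}\varphi(a)\lesssim\varphi(m),\qquad\varphi(m)\gtrsim2^{-2m/q}.\tag{A.1}$$
Normalize $\|A\|_*=\|A'\|_*=1$. Covering by boundedly many balls shows that
$$\|\mathbf 1_BA^{[k]}\mathbf 1_{B'}\|_q\lesssim2^{-\alpha k}\varphi(k-i)\varphi(k-j)$$
whenever $\min(i,j)\le k+2$.

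Each row of $A^{[a]}$ has $O(2^{2a})$ nonzero entries. Hölder's inequality therefore gives, for $s\ge4$ and any function or kernel $v$,
$$\|A^{[a]}\diamond v\|_s\lesssim2^{a(1-4/s)}\|A^{[a]}\|_s\|v\|_s.\tag{A.2}$$
The same holds for restrictions of $A^{[a]}$.

Partition $\Lambda$ into squares $\square$ of side $2^a$. A row of $A^{[a]}$ meets at most nine squares, and
$$\|A^{[a]}\mathbf 1_\square\|_s\lesssim2^{-a(1-4/s)}\qquad(2\le s\le q).$$
With $s=2$ this gives $\|A^{[a]}\|_{\rm op}\lesssim2^a$. The rest of (1) follows from (2.3) and (A.1). With (A.2) it gives $\|A^{[a]}\diamond v\|_s\lesssim\|v\|_s$. Then (2) follows from $\|A\diamond v\|_s^2\le\sum_a\|A^{[a]}\diamond v\|_s^2$.

For (3) and (4), fix $i,j,k,B,B'$ as in (2.3), and let $\|h\|_2=1$. Decompose the two factors into $A^{[a]}$ and $A'^{[b]}$. By symmetry we may assume $a\le b$. If $a>k$, only $b\le a+1$ contributes. If $a\le k$, only $|b-k|\le1$ contributes.

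Since $|AhA'|\le A\diamond A'$ pointwise, the first two cases below treat (3) and (4) together.

**Case 1: $a>k$.** By (A.2), the $\ell^q(B\times B')$ norm is $O(\varphi(a-i)\,2^{-\alpha b}\varphi(b-j))$.

**Case 2: $i\le a\le k$.** The intermediate point lies in a ball of radius $2^{a+1}$. By (A.2), the norm is $O(\varphi(a-i)\,2^{-\alpha k}\varphi(k-a)\varphi(k-j))$.

In both cases (A.1) bounds the sum over $a,b$ by $C2^{-\alpha k}\varphi(k-i)\varphi(k-j)$.

**Case 3: $a<i$.** The intermediate point lies in a ball $\tilde B$ of radius $2^{i+1}$. For (3), apply (2) to each column of $\mathbf 1_{\tilde B}A'^{[b]}\mathbf 1_{B'}$. This bounds all $a<i$ together by
$$C\sqrt n\,2^{-\alpha k}\varphi(k-i)\varphi(k-j).$$
For (4), use the squares of side $2^a$ and (A.2):
$$\|A^{[a]}hA'^{[b]}\mathbf 1_{B'}\|_q^q\lesssim\sum_\square\|h\mathbf 1_\square\|_2^q\,\|\mathbf 1_\square A'^{[b]}\mathbf 1_{B'}\|_q^q\lesssim\big(2^{-\alpha k}\varphi(k-a)\varphi(k-j)\big)^q.$$
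Take $q$-th roots and sum over $a<i$, using (A.1). ∎

*Proof of Lemma 2.2.* Let $v(y)=A(0,y)$ and $s=4q$. We claim that
$$\|v\mathbf 1_{\mathbb A_k}\|_s\lesssim2^{-k+2k/s}.\tag{A.3}$$
For $k=0$, this follows by summing the bound on the symbol.

For $k\ge1$, split the symbol with a cutoff that equals $1$ on $|p|\le2^{-k}$, vanishes on $|p|\ge2^{1-k}$, and has Lipschitz constant $O(2^k)$. The low-frequency part of $v$ is $O(2^{-k})$ pointwise. The symbol of the high-frequency part $v_1$ has difference quotients $O((|p|+2^{-k})^{-2})$. The Hausdorff–Young inequality gives
$$\big\|L(e^{2\pi iy_j/L}-1)\,v_1(y)\big\|_s\lesssim2^{2k/s}\qquad(j=1,2).$$
Since $\max_jL|e^{2\pi iy_j/L}-1|\ge4|y|$, this proves (A.3).

Hölder's inequality in the second variable now yields
$$\|\mathbf 1_BA^{[k]}\mathbf 1_{B'}\|_q\le|B|^{1/q}|B'|^{1/q-1/s}\|v\mathbf 1_{\mathbb A_k}\|_s\lesssim2^{-\alpha k}\,2^{-2(k-i)/q}\,2^{-3(k-j)/(2q)}.$$
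This is $O(2^{-\alpha k}\varphi(k-i)\varphi(k-j))$. ∎
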